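\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand\RR{\mathbb{R}}
\newcommand\EE{\mathbb{E}}
\newcommand\GG{\mathbb{G}}
\newcommand\tr{\operatorname{tr}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\av[1]{\langle #1\rangle}
\newcommand\qed{\hfill$\square$\medskip}
\newcommand\proof{\noindent{\sc Proof. }}

\title{\Large\bf Chaotic asymptotic profiles of solutions\\ to viscous Hamilton-Jacobi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Localized solutions to $u_t-\Delta u+|\nabla u|^q=0$ in $\RR^N$ need not become self-similar as $t\to\infty$, and their large time behavior can be chaotic. For every sufficiently large $N$ and every $q\ne (N+6)/(N+5)$ close enough to this value, the equation written in similarity variables is shown to contain a Smale horseshoe made of sign-changing very singular solutions. Each of its orbits is the large time asymptotics of a solution with a smooth and compactly supported initial datum. In particular, there are infinitely many discretely self-similar solutions, and there are compactly supported data whose solutions approach no self-similar solution along any sequence of times.
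\end{abstract}

\section{Introduction}

This paper deals with the behavior as $t\to\infty$ of solutions to
\begin{align}
&u_t-\Delta u+|\nabla u|^q=0\,,\quad x\in\RR^N,\ t>0\,,\label{eq}\\
&u(x,0)=u_0(x)\,,\quad x\in\RR^N,\label{ini}
\end{align}
where $1<q<2$ and $u_0$ is localized. The equation is invariant under the scaling $u\mapsto\lambda^au(\lambda x,\lambda^2t)$ with
$$a:=\frac{2-q}{q-1}\,,$$
and the basic question is whether every solution eventually looks self-similar.

For solutions of constant sign, Benachour, Karch and Lauren\c cot \cite{BKL} identified three regimes. Put $q_c:=(N+2)/(N+1)$. If $q>q_c$, non-negative solutions and small non-positive solutions behave like a multiple of the heat kernel. If $q<q_c$, rapidly decaying non-negative solutions approach the very singular self-similar solution of \cite{BL,BKoL}. Large non-positive solutions approach a self-similar solution of $z_t+|\nabla z|^q=0$. The non-positive case was studied further by Gilding \cite{Gi}, and Gallay and Lauren\c cot \cite{GL} obtained a logarithmically corrected heat kernel for non-negative solutions when $q=q_c$. In each of these regimes the rescaled solution converges to a single profile.

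One may hope that removing the sign condition merely lengthens the list of profiles. Equation \eqref{eq} is scalar and isotropic, it has constant coefficients and a convex nonlinearity, and its flow is an order-preserving contraction in $L^\infty$. Moreover, for the companion equations $u_t-\Delta u\pm|u|^{p-1}u=0$, a Lyapunov functional in similarity variables \cite{EK} excludes non-trivial recurrence among rapidly decaying solutions of any sign. We show that this hope is unfounded. In high dimension the large time dynamics of \eqref{eq} contains the full shift on two symbols, and all of it is reached from data in $\mathcal C_c^\infty(\RR^N)$.

Complicated behavior in scalar parabolic equations is known to arise in two other ways. It can be encoded in the tail of the initial datum, as in the work of V\'azquez and Zuazua \cite{VZ} and of Cazenave, Dickstein and Weissler \cite{CDW}. It can also be encoded in the equation, by designing the nonlinearity, the coefficients or the domain; see Pol\'a\v cik \cite{Po}, Dancer and Pol\'a\v cik \cite{DP}, Prizzi and Rybakowski \cite{PR}, and Carrillo and V\'azquez \cite{CV}. Neither device is available here: the data have no tail, and only the two numbers $N$ and $q$ can be chosen.

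Throughout, the solution to \eqref{eq}-\eqref{ini} with $u_0\in W^{1,\infty}(\RR^N)$ is the unique bounded classical solution, which is global \cite{GGK}.

\bigskip

{\bf Notations.} The norm of $L^p(\RR^N)$ is $\|\cdot\|_p$, and $\mathcal W:=W^{1,1}(\RR^N)\cap W^{1,\infty}(\RR^N)$. We write $\GG$ for the manifold of orthogonal projections $\Pi$ of rank four in $\RR^6$, and $\Pi^\perp:=I-\Pi$. The exponent for which $a=N+4$ is
$$q_*:=\frac{N+6}{N+5}\in(1,q_c)\,.$$

\section{Results and comments}

\subsection{Chaotic large time behavior}

The profile of a solution $u$ at time $t$ is $\hat u(t):=t^{a/2}u(\sqrt t\,\cdot,t)$. If $u$ solves \eqref{eq} for $t>1$ with $u(1)=f$, we set $\mathcal S_sf:=\hat u(e^{2s})$. By scale invariance $(\mathcal S_s)_{s\ge0}$ is a semiflow. Its equilibria are the profiles of self-similar solutions.

A flow on a compact set is a {\it suspension of the two-shift} if it has a global cross-section, with positive continuous return time, on which the return map is topologically conjugate to the shift on $\{0,1\}^{\mathbb Z}$.

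\begin{theo}\label{th}
There is $N_0$ such that, for every $N\ge N_0$, there is $\eta_N>0$ with the following property. If $0<|q-q_*|<\eta_N$, there is a compact set $\mathcal K\subset\mathcal W$ of sign-changing functions, bounded in $L^2(\RR^N,e^{|x|^2/4}dx)$, such that:

a) The semiflow $\mathcal S$ restricts to a flow on $\mathcal K$, which is a suspension of the two-shift. For each $f\in\mathcal K$,
$$U_f(x,t):=t^{-a/2}\,\big(\mathcal S_{(\ln t)/2}f\big)(x/\sqrt t)$$
is a classical solution to \eqref{eq} in $\RR^N\times(0,\infty)$.

b) For each $f\in\mathcal K$ there is $u_0\in\mathcal C_c^\infty(\RR^N)$ whose solution satisfies, for every $p\in[1,\infty]$,
\begin{equation}\label{conv}
\lim_{t\to\infty}t^{\frac a2-\frac N{2p}}\Big(\|u(t)-U_f(t)\|_p+t^{1/2}\|\nabla u(t)-\nabla U_f(t)\|_p\Big)=0\,.
\end{equation}
\end{theo}

The $U_f$ are very singular solutions: as $t\to0$, $U_f(t)$ tends to zero in $L^1(\{|x|>r\})$ for each $r>0$, while $\|U_f(t)\|_1\to\infty$. Any sequence of two symbols can thus be prescribed as the itinerary, in logarithmic time, of a solution with compactly supported datum.

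\begin{cor}\label{co}
Let $N$ and $q$ be as in Theorem \ref{th}.

a) There are infinitely many very singular solutions, distinct modulo scaling, which satisfy $U(x,t)=\lambda^aU(\lambda x,\lambda^2t)$ for some $\lambda>1$ but are not self-similar. Each one is the large time asymptotics of a solution with datum in $\mathcal C_c^\infty(\RR^N)$.

b) There is $u_0\in\mathcal C_c^\infty(\RR^N)$ such that the set of limit points of $\hat u(t)$ in $\mathcal W$ as $t\to\infty$ is all of $\mathcal K$. This set carries positive topological entropy and contains no self-similar profile.

c) In both cases, $\hat u(t)$ does not converge even modulo rotations.
\end{cor}

\noindent{\it Remark 2.1.} A continuous functional which is non-increasing along $\mathcal S$ is constant on $\mathcal K$. Hence \eqref{eq} has in general no strict Lyapunov functional in similarity variables.

\medskip

\noindent{\it Remark 2.2.} The set $\mathcal K$ is of saddle type, and we do not claim that it attracts an open set of data. The constants $N_0$ and $\eta_N$ are not explicit. Whether the same phenomenon occurs for $N=2$ or $3$ is left open.

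\subsection{Method of proof}

As in \cite{Wa,GL}, we use a center manifold in similarity variables. At $q=q_*$ the Hermite modes of degree four are neutral. For functions which are radial in each of six groups of variables, they are indexed by symmetric $6\times6$ matrices. The reduced equation is given by integrals which we cannot evaluate. As $N\to\infty$, however, it tends to a gradient system having $\GG$ as a manifold of equilibria.

The main step is to compute the drift along $\GG$, which is of order $1/N$. It is an explicit polynomial vector field which is not a gradient, and it depends on the relative sizes of the six groups. These sizes supply the parameters that the equation itself lacks. Four large groups are tuned to a Bogdanov-Takens point, a small fifth group oscillates periodically, and it forces a still smaller sixth group into chaos. Nilpotent singularities are a known source of chaos in coupled identical systems \cite{NPQT}, and so is periodic forcing near a double zero eigenvalue \cite{GH,Ya}.

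Section 3 collects preliminary material. The drift is computed in Section~4, and its horseshoe is constructed in Section 5. Theorem \ref{th} and Corollary \ref{co} are proved in Section 6.

\section{Preliminary results}

\subsection{Horseshoes}

A {\it horseshoe} of a $\mathcal C^1$ vector field in finite dimension is a compact hyperbolic invariant set on which the flow is a suspension of the two-shift. We use the following classical facts \cite{GH,KH,Sh}.

\begin{itemize}
\item[(H1)] A horseshoe persists under $\mathcal C^1$-small perturbations of the vector field. It is unchanged if the field is multiplied by a non-vanishing $\mathcal C^1$ function of either sign.
\item[(H2)] There is a horseshoe in every neighborhood of the union of a hyperbolic periodic orbit and a transverse homoclinic orbit.
\item[(H3)] A block triangular linear flow over a compact set is hyperbolic if its diagonal blocks are. In particular, a horseshoe in an invariant submanifold is a horseshoe in the ambient space if the linearized flow on the normal bundle is hyperbolic over it. This applies to a horseshoe in a center manifold, close to the equilibrium.
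\end{itemize}

We also use the persistence of normally hyperbolic manifolds \cite{Fe,HPS}.

\begin{itemize}
\item[(H4)] Let a smooth field $G_0$ have a compact manifold of equilibria whose normal eigenvalues have non-zero real parts. Every field $G$ which is $\mathcal C^1$-close to $G_0$ has a normally hyperbolic invariant manifold, which is a normal graph over the original one with $\mathcal C^1$-norm $O(\|G-G_0\|_{\mathcal C^1})$.
\end{itemize}

\subsection{Similarity variables}

For $q\neq q_*$, put $\mu:=|a-N-4|$ and
\begin{equation}\label{sim}
u(x,t)=-\kappa\,t^{-a/2}w(y,s)\,,\qquad y=x/\sqrt{2t}\,,\quad s=\tfrac12\ln t\,.
\end{equation}
We choose $\kappa>0$ so that $2^{1-q/2}\kappa^{q-1}=\mu C_N$, where $C_N:=N^{-q_*/2}(2\pi e)^{N(q_*-1)/2}$. Then \eqref{eq} becomes
\begin{equation}\label{weq}
w_s=\mathcal Lw+\mu\mathcal R(w)\,,
\end{equation}
$$\mathcal Lw:=\Delta w+y\cdot\nabla w+(N+4)w\,,\qquad\mathcal R(w):=\pm w+C_N|\nabla w|^q,$$
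where $\pm$ is the sign of $a-N-4$.

Split $y=(y_1,\dots,y_6)\in\RR^{n_1}\times\dots\times\RR^{n_6}$ and let $\gamma(y):=(2\pi)^{-N/2}e^{-|y|^2/2}$. Let $H$ be the space of functions in $L^2(\gamma^{-1}dy)$ which are invariant under $\Gamma:=O(n_1)\times\dots\times O(n_6)$. Multiplication by $\gamma^{-1/2}$ conjugates $\mathcal L$ to a harmonic oscillator. Thus $\mathcal L$ is self-adjoint in $H$, with compact resolvent and eigenvalues $4,2,0,-2,\dots$, and $\mathcal C_c^\infty\cap H$ is a core. We work in $X:=D((5-\mathcal L)^{3/4})$, which embeds in $W^{1,1}(\RR^N)$.

\begin{lem}\label{reg}
Let $N\ge 6$ be fixed and let $q$ be close to $q_*$.

a) The map $\mathcal R:X\to H$ is $\mathcal C^1$. Its derivative is bounded and H\"older continuous on bounded sets, uniformly in $q$.

b) A solution to \eqref{weq} which is bounded in $X$ for $s\ge0$ is classical, and is bounded in $\mathcal C^{1,1/2}(\RR^N)$ for $s\ge1$. If $w(0)\in\mathcal C_c^\infty$, the latter bound holds for $s\ge0$.
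\end{lem}

\proof The map $w\mapsto\gamma^{-1/2}\nabla w$ is bounded from $D((5-\mathcal L)^{1/2})$ to $L^2$ and from $D(\mathcal L)$ to $H^1$. By interpolation it maps $X$ into $H^{1/2}$, which embeds in $L^{2q}$ because $q<N/(N-1)$. Since $\gamma^{-1/2}|\nabla w|^q=\gamma^{(q-1)/2}|\gamma^{-1/2}\nabla w|^q$, a) follows from H\"older's inequality.

For b), use the Duhamel formula for \eqref{eq} on bounded time intervals, together with
$$\|\nabla e^{t\Delta}\|_{L^{p/q}\to L^r}\le Ct^{-\frac12-\frac N2(\frac qp-\frac1r)}.$$
Since $q-1<1/N$, a bound on the gradient in $L^p$ with $p\ge2$ gives one in $L^r$ with $1/r=(1/p-1/(2N))^+$. Starting from $p=2$, we reach $L^\infty$ in $N$ steps. Linear parabolic regularity gives the rest. \qed

To describe $\ker\mathcal L$, we set
$$\varepsilon:=\sqrt{\frac2N}\,,\quad\theta_i:=\frac{n_i}N\,,\quad\omega_i:=\sqrt{\theta_i}\,,\quad t_i:=\frac1{\omega_i}\,,\quad\xi_i:=\frac{|y_i|^2-n_i}{\sqrt{2n_i}}\,.$$
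The radial Hermite polynomials of degrees two and four in $y_i$ are $\xi_i$ and $\xi_i^2-1-2\varepsilon t_i\xi_i$. Hence $\ker\mathcal L$ consists of the functions $h_M\gamma$, where $M$ is a symmetric $6\times6$ matrix and
$$h_M:=M\xi\cdot\xi-\tr M-2\varepsilon\,\tau\cdot\xi\,,\qquad\tau_i=\tau_i(M):=t_iM_{ii}\,.$$
Let $\EE$ denote integration against $\gamma$. The orthogonal projection of $C_N|\nabla(h_M\gamma)|^{q_*}$ on $\ker\mathcal L$ is $h_{F(M)}\gamma$, where, for all $M'$,
\begin{equation}\label{F}
\EE[h_{F(M)}h_{M'}]=\EE\Big[N^{-q_*/2}e^{-(q_*-1)(|y|^2-N)/2}\,|\nabla_yh_M-yh_M|^{q_*}\,h_{M'}\Big].
\end{equation}
The map $F$ is $\mathcal C^1$, even and positively homogeneous of degree $q_*$. Our goal in the next two sections is to find a horseshoe for
\begin{equation}\label{red}
\dot M=-M+F(M)\,.
\end{equation}

\section{The large dimension limit}

Put $c:=\frac38(e^2-2)$. For $\Pi\in\GG$, define
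\begin{equation}\label{A}
\mathcal A(\Pi)_{ij}:=2t_it_j(\Pi_{ij})^2-4t_i(\Pi\omega)_i\,\delta_{ij}+(t_i\Pi_{ii}-c\,\omega_i)\,\omega_j\,.
\end{equation}
The limit equation on $\GG$ is
\begin{equation}\label{lim}
\dot\Pi=\Pi^\perp\mathcal A(\Pi)\,\Pi+\Pi\,\mathcal A(\Pi)^T\,\Pi^\perp .
\end{equation}
It depends only on $\theta$, and makes sense for all $\theta\in(0,1)^6$ with $\sum\theta_i=1$.

\begin{prop}\label{pr4}
Assume that \eqref{lim} has a horseshoe for some $\theta=\theta^0$, and choose the $n_i$ so that $n_i/N\to\theta_i^0$ as $N\to\infty$. Then \eqref{red} has a horseshoe for all large $N$.
\end{prop}

All estimates in this section are uniform for $\theta$ near $\theta^0$. The symbols $\nabla$ and $\partial_i$ now refer to $\xi\in\RR^6$, we write $\xi_v:=\xi\cdot v$, and $\av\cdot$ is the mean for the standard Gaussian law on $\RR^6$. With $h^0_M:=M\xi\cdot\xi-\tr M$, define $F_0$ by
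$$2\tr\big(F_0(M)M'\big)=\av{|h_M^0|\,h^0_{M'}}\,.$$

\begin{lem}\label{exp}
On bounded subsets of $\{\tr M=4\}$, $F_0$ is smooth and $F=F_0+F_1+F_2$ with
\begin{equation}\label{dec}
\|F_1\|_{\mathcal C^2}\le C\varepsilon^2|\ln\varepsilon|\,,\qquad\|F_2\|_{\mathcal C^1}\le C\varepsilon^3 .
\end{equation}
For $\Pi\in\GG$, we have $F_0(\Pi)=\lambda_0\Pi$ with $\lambda_0:=10e^{-2}-1>0$. On the symmetric matrices commuting with $\Pi$, taken modulo $\RR\Pi$, the eigenvalues of $DF_0(\Pi)-\lambda_0$ are $\frac83e^{-2}$ and $-4e^{-2}$. Finally,
\begin{equation}\label{drift}
\Pi^\perp F(\Pi)\,\Pi=\tfrac43e^{-2}\varepsilon^2\,\Pi^\perp\mathcal A(\Pi)\,\Pi+o(\varepsilon^2)\quad\mbox{in }\ \mathcal C^1(\GG)\,.
\end{equation}
\end{lem}

\proof {\bf STEP 1. Regularity.} Write $h=h_M$ and $h'=h_{M'}$, and let $J$ be the right-hand side of \eqref{F}. We have $|y|^2=N(1+\varepsilon\xi_\omega)$ and $q_*=1+\varepsilon^2/(2+5\varepsilon^2)$. Splitting $\nabla_yh-yh$ into its components parallel and orthogonal to $y$ gives
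$$J=\EE\big[\varrho\,(g^2+\varepsilon^2|\mathbf b|^2)^{q_*/2}h'\big],$$
where
\begin{align*}
\ell&:=\frac{(\omega+\varepsilon\xi)\cdot\nabla h}{1+\varepsilon\xi_\omega}\,,&
\mathbf b_i&:=\Big(\frac{1+\varepsilon t_i\xi_i}{1+\varepsilon\xi_\omega}\Big)^{1/2}(\partial_ih-\omega_i\ell)\,,\\
g&:=h-\varepsilon\ell\,,&
\varrho&:=(1+\varepsilon\xi_\omega)^{q_*/2}\exp\Big(-\frac{\varepsilon\xi_\omega}{2+5\varepsilon^2}\Big).
\end{align*}
The $\xi_i$ are independent normalized Gamma variables. Their joint density $p_\varepsilon$ is proportional to $\prod_i(1+\varepsilon t_i\xi_i)_+^{(\varepsilon t_i)^{-2}-1}e^{-\xi_i/(\varepsilon t_i)}$, and each of their moments is bounded uniformly in $\varepsilon$.

Let $\phi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The integrand in \eqref{F} and its derivative in $M$ are bounded by a fixed polynomial in $\xi$. Inserting the factor $\phi(\varepsilon|\xi|^4)$ therefore changes $J$ by $O(\varepsilon^3)$ in $\mathcal C^1$. By Stirling's expansion,
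$$W:=\phi(\varepsilon|\xi|^4)\,\varrho\,p_\varepsilon\,h'$$
is smooth in $(\xi,\varepsilon)$ up to $\varepsilon=0$, and each derivative is $O(e^{-|\xi|^2/4})$. On its support, $g$ and $\mathbf b$ are smooth with polynomially bounded derivatives, and
$$\xi\cdot\nabla g=2g+8+O\big(\varepsilon(1+|\xi|)\big)\ge2g+7\,.$$
Thus $g$ crosses $[-2,2]$ at most once along each ray, with $\xi\cdot\nabla g\ge3$. In polar coordinates, this gives for small $\eta>0$
\begin{equation}\label{log}
\int_{\operatorname{supp}W}\frac{e^{-|\xi|^2/8}}{|g|+\eta^4}\,d\xi\le C|\ln\eta|\,.
\end{equation}

Let $\eta$ and $\bar q$ be the actual values of $\varepsilon$ and $q_*$. We keep them fixed in
$$\Phi(g,\mathbf b):=(g^2+\eta^2|\mathbf b|^2+\eta^8)^{\bar q/2}-|g|\,,$$
and treat $\varepsilon\in[0,\eta]$ as a variable in
$$J^0(M,\varepsilon):=\int|g|\,W\,d\xi\,,\qquad J^1(M,\varepsilon):=\int\Phi(g,\mathbf b)\,W\,d\xi\,.$$
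The added term $\eta^8$ changes the power and its first derivatives by at most $\eta^4(|g|+\eta^4)^{-1}$ times a polynomial. By \eqref{log},
\begin{equation}\label{J}
J=J^0(\cdot,\eta)+J^1(\cdot,\eta)+O(\eta^3)\quad\mbox{in }\ \mathcal C^1 .
\end{equation}

Let $\partial$ be a derivative in $M$ or $\varepsilon$, and put $\mathbf v:=-\phi(|g|)\,\partial g\;\xi/(\xi\cdot\nabla g)$. Integration by parts yields
\begin{align*}
\partial\int\Phi W={}&\int\Phi\,\big(\partial W+\operatorname{div}(\mathbf vW)\big)\\
&+\int\big[(1-\phi(|g|))\,\Phi_g\,\partial g+\Phi_{\mathbf b}\cdot(\partial+\mathbf v\cdot\nabla)\mathbf b\big]W .
\end{align*}
This formula can be iterated, and it never differentiates $\Phi$ in $g$ where $|g|<1$. Applied to $|g|$ in place of $\Phi$, it shows that $J^0$ is smooth in $(M,\varepsilon)$. Since $\bar q-1=O(\eta^2)$, the function $\Phi$ and those of its derivatives which occur in two iterations are bounded by $\eta^2(|g|+\eta^4)^{-1}$ times a polynomial. Hence
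\begin{equation}\label{J1}
\|J^1\|_{\mathcal C^2(M,\varepsilon)}\le C\eta^2|\ln\eta|\,.
\end{equation}
The term of order $\varepsilon$ in $J^0$ vanishes, its integrand being odd in $\xi$. Also, $\EE[h_Mh_{M'}]=2\tr(MM')+O(\varepsilon^2)$. This proves \eqref{dec}.

Because $\nabla g\neq0$ on $\{g=0\}$, the Taylor coefficients of $J^0$ in $\varepsilon$ are obtained by expanding the integrand in the sense of distributions. The same holds with $h$ in place of $g$. The third and fourth cumulants of $\xi_i$ are $2\varepsilon t_i$ and $6\varepsilon^2t_i^2$, so the expansion of $p_\varepsilon$ reads
\begin{equation}\label{edge}
\EE f=\av f+\frac\varepsilon3\sum_it_i\av{\partial_i^3f}+\frac{\varepsilon^2}4\sum_it_i^2\av{\partial_i^4f}+\frac{\varepsilon^2}{18}\sum_{i,j}t_it_j\av{\partial_i^3\partial_j^3f}+O(\varepsilon^3).
\end{equation}

\medskip

\noindent{\bf STEP 2. The Gaussian limit.} Let $M=\Pi\in\GG$, $R:=|\Pi\xi|^2$ and $\mathfrak s:=\sgn(R-4)$. Denote by $\av\cdot_n$ the mean for the $\chi^2$ law with $n$ degrees of freedom. For a multi-index with $|\alpha|=2j$,
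\begin{equation}\label{gauss}
\begin{gathered}
\av{\psi(R)(\Pi\xi)^\alpha}=\av\psi_{4+2j}\av{(\Pi\xi)^\alpha}\,,\qquad\av\psi_{n+2}-\av\psi_n=2\av{\psi'}_{n+2}\,,\\
\av{\partial^\alpha[\psi(R)]}=2^j\av{\psi^{(j)}}_{4+2j}\av{(\Pi\xi)^\alpha}\,.
\end{gathered}
\end{equation}
The first identity follows from polar coordinates and the second from an integration by parts. The third follows from the second by differentiating at $v=0$ the formula $\av{\psi(|\Pi(\xi+v)|^2)}=e^{-r}\sum_jr^j\av\psi_{4+2j}/j!$, where $r=|\Pi v|^2/2$. Direct integration gives
\begin{equation}\label{table}
e^2\big(\av{\mathfrak s}_n-\lambda_0\big)=-4,\ 0,\ \tfrac83,\ 4\qquad\mbox{for }\ n=4,\ 6,\ 8,\ 10\,.
\end{equation}

The derivative $DF_0(\Pi)$ corresponds to the bilinear form $\av{\mathfrak s\,h^0_{M'}h^0_{M''}}$. It acts by $\av{\mathfrak s}_8$ on trace-free matrices supported in the range of $\Pi$, and by $\av{\mathfrak s}_4$ on matrices supported in $\ker\Pi$. On $\Pi$ itself it acts by
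$$\tfrac18\av{\mathfrak s(R-4)^2}=3\av{\mathfrak s}_8-4\av{\mathfrak s}_6+2\av{\mathfrak s}_4=\lambda_0\,.$$
Since $F_0(\Pi)=DF_0(\Pi)\Pi$, the assertions on $F_0$ follow.

\medskip

\noindent{\bf STEP 3. The drift.} Take $M'=vd^T+dv^T$ with $\Pi v=v$ and $\Pi d=0$, and put $\bar\omega:=\Pi\omega$. Then
\begin{gather*}
h=R-4-2\varepsilon\xi_\tau\,,\qquad h'=2\xi_v\xi_d-4\varepsilon\sum_it_iv_id_i\xi_i\,,\qquad\varrho=1-\tfrac14\varepsilon^2\xi_\omega^2+O(\varepsilon^3)\,,\\
g=h-2\varepsilon\xi_{\bar\omega}+2\varepsilon^2(\xi_\omega\xi_{\bar\omega}-R+\tau\cdot\omega)+O(\varepsilon^3)\,.
\end{gather*}
The product of $\xi_d$ with a function of $\Pi\xi$ has zero Gaussian mean. At $\varepsilon=0$, both $g$ and $\mathbf b$ are functions of $\Pi\xi$, so $J^1(\Pi,0)=0$ for all such $M'$. By \eqref{J1}, the contribution of $J^1$ to \eqref{J} is $O(\eta^3|\ln\eta|)$ in $\mathcal C^1(\GG)$. For the same reason we may discard the terms of order $\varepsilon^2$ in $|g|-|h|$ which depend only on $\Pi\xi$. Thus
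$$J-\lambda_0\EE[hh']=T_1+T_2+T_3+o(\varepsilon^2)\quad\mbox{in }\ \mathcal C^1(\GG)\,,$$
where
\begin{gather*}
T_1:=\EE[(|h|-\lambda_0h)h']\,,\qquad T_2:=-2\varepsilon\,\EE[\sgn(h)\,\xi_{\bar\omega}h']\,,\\
T_3:=\varepsilon^2\av{(4\mathfrak s\,\xi_\omega\xi_{\bar\omega}-\tfrac12|R-4|\xi_\omega^2)\,\xi_v\xi_d}\,.
\end{gather*}

The term $T_1$ is half the derivative of $\EE[h|h|-\lambda_0h^2]$ along $\GG$ in the direction $M'$. With $\psi(R):=(\mathfrak s-\lambda_0)(R-4)^2$, we have
$$h|h|-\lambda_0h^2=\psi-2\varepsilon\psi'\xi_\tau+2\varepsilon^2\psi''\xi_\tau^2+\cdots .$$
In its expectation the terms of orders $1$ and $\varepsilon$ vanish. By \eqref{gauss} and \eqref{table},
$$e^2\av{\psi''}_4=-8,\quad\av{\psi''}_6=0,\quad e^2\av{\psi''}_8=\tfrac{16}3,\quad e^2\av{\psi'''}_8=\tfrac83,\quad e^2\av{\psi'''}_{10}=\tfrac43 .$$
By \eqref{edge}, the coefficient of $\varepsilon^2$ is the sum of
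\begin{align*}
\tfrac14\sum t_i^2\av{\partial_i^4\psi}&=16e^{-2}|\tau|^2,\\
\tfrac1{18}\sum t_it_j\av{\partial_i^3\partial_j^3\psi}&=e^{-2}\Big(\tfrac{32}9\sum t_it_j(\Pi_{ij})^3+\tfrac{16}3|\Pi\tau|^2\Big),\\
-\tfrac23\sum t_i\av{\partial_i^3(\psi'\xi_\tau)}&=-\tfrac{64}3e^{-2}|\Pi\tau|^2,\\
2\av{\psi''\xi_\tau^2}&=-16e^{-2}|\Pi^\perp\tau|^2 .
\end{align*}
In the third line we used $\av{\partial_i^3(\psi'\xi_\tau)}=\av{\tau\cdot\nabla\partial_i^3\psi'}+3\tau_i\av{\partial_i^2\psi'}$. All the terms containing $\tau$ cancel, and so
$$T_1=\tfrac{32}3e^{-2}\varepsilon^2\sum_{i,j}t_it_j(\Pi_{ij})^2d_iv_j+O(\varepsilon^3)\,.$$

Next, put $I_1:=\sum t_i\bar\omega_id_iv_i$ and $I_2:=(\tau\cdot d)(\omega\cdot v)$. The expectation in $T_2$ vanishes at $\varepsilon=0$. Its coefficient of order $\varepsilon$ has three contributions, coming from $p_\varepsilon$, $h'$ and $\sgn h$. They are, respectively,
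\begin{align*}
2\sum t_id_i\av{\mathfrak s\,\xi_{\bar\omega}\xi_v((\Pi\xi)_i^2-\Pi_{ii})}&=2\av{\mathfrak s}_8(2I_1+I_2)-2\lambda_0I_2\,,\\
-4\sum t_iv_id_i\av{\mathfrak s\,\xi_{\bar\omega}\xi_i}&=-4\lambda_0I_1\,,\\
-4\av{\mathfrak s'(R)\,\xi_\tau\xi_{\bar\omega}\xi_v\xi_d}&=-4\av{\mathfrak s'}_6I_2=-8e^{-2}I_2\,.
\end{align*}
Their sum is $\frac83e^{-2}(4I_1-I_2)$, whence $T_2=\frac{16}3e^{-2}\varepsilon^2(I_2-4I_1)+O(\varepsilon^3)$.

Finally, $\av{|R-4|}_6=6\av{\mathfrak s}_8-4\av{\mathfrak s}_6=2\lambda_0+16e^{-2}$, so
$$T_3=\varepsilon^2(2\lambda_0-16e^{-2})(\omega\cdot d)(\omega\cdot v)=-\tfrac{16}3e^{-2}\varepsilon^2c\,(\omega\cdot d)(\omega\cdot v)\,.$$
Altogether, $T_1+T_2+T_3=\frac{16}3e^{-2}\varepsilon^2\,d\cdot\mathcal A(\Pi)v+O(\varepsilon^3)$. On the other hand, \eqref{F} and \eqref{dec} give
$$J-\lambda_0\EE[hh']=\EE[h_{F(\Pi)-\lambda_0\Pi}\,h']=4\,d\cdot F(\Pi)v+O(\varepsilon^3)\,.$$
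By Step 1 these expansions hold in $\mathcal C^1(\GG)$, and \eqref{drift} follows. \qed

\noindent{\sc Proof of Proposition \ref{pr4}.} On $\{\tr M=4\}$, put $\Lambda:=\frac14\tr F$ and $G(M):=F(M)-\Lambda(M)M$, and define $G_0$ from $F_0$ in the same way. By Lemma \ref{exp}, $\GG$ is a normally hyperbolic manifold of equilibria of $G_0$. By (H4), $G$ has an invariant manifold $\{\Pi+\nu(\Pi)\}$, where $\nu(\Pi)$ commutes with $\Pi$ and $\|\nu\|_{\mathcal C^1}=O(\varepsilon^2|\ln\varepsilon|)$.

For $M$ near $\GG$, let $\pi(M)$ be the spectral projection for the four largest eigenvalues. Then $\pi(\Pi+\nu(\Pi))=\Pi$. Since $F_0$ is $O(6)$-equivariant, $F_0(M)$ commutes with $M$, and therefore $D\pi(M)F_0(M)=0=D\pi(M)M$. The flow on the invariant manifold is thus
$$\dot\Pi=\big[D\pi\,(F_1+F_2)\big](\Pi+\nu(\Pi))\,.$$
By \eqref{dec}, replacing $\nu$ by $0$ changes this field by $O(\varepsilon^3)$ in $\mathcal C^1$. Moreover, $D\pi(\Pi)M'=\Pi^\perp M'\Pi+\Pi M'\Pi^\perp$. By \eqref{drift}, the field divided by $\frac43e^{-2}\varepsilon^2$ converges in $\mathcal C^1$ to \eqref{lim} with $\theta=\theta^0$. By (H1) and (H3), $G$ has a horseshoe for large $N$, and $\Lambda>\lambda_0/2$ on it.

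In \eqref{red}, write $M=\rho^{1/(q_*-1)}\tilde M$ with $\tr\tilde M=4$ and $\rho>0$, and divide the field by $\rho$. We obtain
$$\tilde M'=G(\tilde M)\,,\qquad\rho'=(q_*-1)\big(\Lambda(\tilde M)\rho-1\big)\,.$$
Over each orbit of the horseshoe, the second equation has exactly one bounded solution, given by
$$\rho(0)=(q_*-1)\int_0^\infty\exp\Big(-(q_*-1)\int_0^\sigma\Lambda(\tilde M)\Big)\,d\sigma>0\,.$$
This value depends continuously on $\tilde M(0)$, and the $\rho$-direction is uniformly expanding. By (H3) and (H1), the graph of this function is a horseshoe for \eqref{red}. \qed

\section{A horseshoe for the limit equation}

\begin{prop}\label{pr5}
There is $\theta\in(0,1)^6$ with $\sum\theta_i=1$ for which \eqref{lim} has a horseshoe.
\end{prop}

\subsection{A system of six particles}

Write $\Pi=PP^T$, where $P$ is a $6\times4$ matrix with orthonormal columns, and denote its rows by $\omega_ip_i$. Thus $p_i\in\RR^4$ and $\sum\theta_ip_ip_i^T=I$. Equation \eqref{lim} is induced by $\dot P=\Pi^\perp\mathcal AP$, that is, by
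$$\dot p_i=V(p_i)-\sum_j\theta_j(p_i\cdot p_j)V(p_j)\,,$$
where
$$V(p):=2\sum_j\theta_j(p\cdot p_j)^2p_j-4(p\cdot\bar p)\,p+(|p|^2-c)\,\bar p\,,\qquad\bar p:=\sum_j\theta_jp_j\,.$$

In this section $x$ and $y$ denote vectors of $\RR^4$. Where $p_1,\dots,p_4$ are independent, the relations
$$p_5=p_1+\sum_{i\le4}x_ip_i\,,\qquad p_6=p_1+\sum_{i\le4}y_ip_i$$
define a chart $(x,y)$ of $\GG$. We divide the vector field by two. The sum in the equation for $\dot p_i$ is a fixed linear map applied to $p_i$, so it drops out, and
\begin{equation}\label{chart}
2\sum_{i\le4}\dot y_ip_i=V(p_6)-V(p_1)-\sum_{i\le4}y_iV(p_i)\,,
\end{equation}
with the same equation for $x$ and $p_5$. In any basis, the matrix of the scalar product is the inverse of the matrix of second moments of the particles. The system for $(x,y)$ is therefore analytic in $(x,y,\theta)$ up to and including $\theta_5=0$ and $\theta_6=0$. By (H1), it suffices to find a horseshoe when
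$$\theta=\big((1-\beta)m_1,\,m_2,\,m_3,\,m_4,\,\beta m_1,\,0\big),\qquad m_i>0,\quad\sum m_i=1,\quad0<\beta<1 .$$
The sixth particle then has no influence on the others, and the system is triangular:
\begin{equation}\label{tri}
\dot x=Z(x;x)\,,\qquad\dot y=Z(y;x)\,.
\end{equation}

At $x=0$ we have $p_i\cdot p_j=\delta_{ij}/m_i$ for $i,j\le4$. Put $\vartheta:=(m_1,-m_2,-m_3,-m_4)$. By \eqref{chart}, $Y:=Z(\cdot\,;0)$ is given by
\begin{equation}\label{Y}
\begin{gathered}
Y_i(y)=\varpi_i+\frac{m_i}2\Big(\sum_j\varpi_j+cz\Big)-2(\delta_{i1}+y_i)z\,,\\
\varpi_i:=\frac{y_i}{\vartheta_i}+\frac{y_i^2}{m_i}\,,\qquad z=z(y):=\sum_jy_j\,.
\end{gathered}
\end{equation}
We write $Y(y)=Ly+Q(y,y)$, with $Q$ symmetric and bilinear.

\begin{lem}\label{coup}
$Z(y;x)=Ly+Q(y,y)-2\beta Q(y,x)+\beta(Ly)_1\,x+O\big((|x|+|y|)^3\big)$.
\end{lem}

\proof Use the basis $(p_*,p_2,p_3,p_4)$, where $p_*:=(1-\beta)p_1+\beta p_5$. Merging the first and fifth particles at their barycenter $p_*$ changes the moments by $O(|x|^2)$. Hence $\frac12V(p)$ is the sum of a linear function of $p$, of $Y(p-p_*)$, and of a polynomial in $p$ with coefficients $O(|x|^2)$.

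In this basis $p_1-p_*=-\beta x+O(|x|^2)$, and $\sum y_ip_i$ has coordinates $Cy=y-\beta y_1x+O(|x|^2|y|)$. Since $Y(p_i-p_*)=0$ for $i=2,3,4$, \eqref{chart} gives, up to cubic terms,
$$CZ=Y(Cy+p_1-p_*)-(1+y_1)Y(p_1-p_*)=Ly+Q(y,y)-2\beta Q(y,x)\,.$$
It remains to apply $C^{-1}$. \qed

\subsection{A Bogdanov-Takens point}

\begin{lem}\label{BT}
There is $m^*$ with the following properties.

a) At $m=m^*$, $L$ has two non-zero real eigenvalues and a Jordan block of size two for the eigenvalue $0$.

b) For $m$ near $m^*$, let $\sigma^2-\mu_2\sigma-\mu_1$ be the polynomial whose roots are the two small eigenvalues of $L$. Then $m\mapsto(\mu_1,\mu_2)$ is a submersion at $m^*$.

c) At $m=m^*$, $(z,\dot z)$ are coordinates on the center manifold of $\dot y=Y(y)$, and
$$\ddot z=Az^2+Bz\dot z+O(\dot z^2+|z|^3)\qquad\mbox{with }\ AB\ne0\,.$$
\end{lem}

\proof Put $k:=(c+2)/3=(3e^2+10)/24$ and $Ky:=y-\frac13z(y)m$, so that $\det K=2/3$. Summing \eqref{Y} over $i$ and eliminating $\sum\varpi_j$, we get $KY(y)=\tilde Ly+\tilde Q(y,y)$, where
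$$(\tilde Ly)_i=\frac{y_i}{\vartheta_i}+(km_i-2\delta_{i1})z\,,\qquad\tilde Q_i(y,y)=m_i\Big[\Big(\frac{y_i}{m_i}-z\Big)^2-\frac{z^2}3\Big].$$
The vector $l(\sigma)$ with entries $\vartheta_i/(1-\sigma\vartheta_i)$ satisfies
\begin{equation}\label{left}
l(\sigma)\cdot(\tilde L-\sigma K)y=\chi(\sigma)\,z(y)\,,
\end{equation}
where
$$\chi(\sigma):=1+\Big(k+\frac\sigma3\Big)\sum_i\frac{m_i\vartheta_i}{1-\sigma\vartheta_i}-\frac{2m_1}{1-\sigma m_1}\,.$$
Also, $\det(\tilde L-\sigma K)=\chi(\sigma)\prod_i(\vartheta_i^{-1}-\sigma)$. Write $l=\sum l^{(j)}\sigma^j$, $\chi=\sum\chi_j\sigma^j$ and $S_j:=m_2^j+m_3^j+m_4^j$. Then $\chi_0=1-2m_1+k(m_1^2-S_2)$ and, for $j\ge1$,
$$\chi_j=k\big(m_1^{j+2}-(-1)^jS_{j+2}\big)+\tfrac13\big(m_1^{j+1}+(-1)^jS_{j+1}\big)-2m_1^{j+1}.$$

We fix $m_1=0.356$, so that $S_1=0.644$. The conditions $\chi_0=\chi_1=0$ read
$$S_2=m_1^2+\frac{1-2m_1}k\,,\qquad S_3=\frac{2m_1^2}k+\frac{1-2m_1}{3k^2}-m_1^3\,.$$
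The approximate values below are rational functions of $k\approx1.34029868$, each given to within one unit of its last digit. We find $S_2\approx0.3416135$ and $S_3\approx0.1974382$. By Newton's identities, $m_2,m_3,m_4$ must be the roots of
$$T^3-0.644\,T^2+e_2T-e_3\,,\qquad e_2\approx0.0365613\,,\quad e_3\approx0.0003282\,.$$
This cubic has signs $-,+,-,+$ at $T=0$, $0.03$, $0.1$, $1$. It therefore has roots $0<m_4<0.03<m_3<0.1<m_2$, which define $m^*$. Newton's identities also give $S_4\approx0.114872$ and $S_5\approx0.066871$, whence
$$\chi_2\approx-0.1418\,,\qquad\chi_3\approx0.0322\,.$$

Thus $0$ is an eigenvalue of algebraic multiplicity exactly two. The residues of $\chi$ at the consecutive poles $-1/m_4$ and $-1/m_3$ have the same sign, so a real eigenvalue lies between them. The last eigenvalue is then real as well. Put
$$\nu_1:=1-km_1\,,\qquad\nu_i:=km_i-1\ \ (i\ge2)\,,$$
$$r^0_i:=m_i(1+\nu_i)\,,\qquad r^1_i:=m_i\vartheta_i\big(\nu_i+\tfrac23\big)\,.$$
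Then $z(r^0)=1-\chi_0=1$ and $z(r^1)=-\chi_1=0$. It follows that $\tilde Lr^0=0$ and $\tilde Lr^1=Kr^0$, which proves a).

Since $m_2,m_3,m_4$ are distinct, $S_2$ and $S_3$ can be varied freely with $m_1$ and $S_1$ fixed. So can $\chi_0$ and $\chi_1$. Near $\sigma=0$, $\chi$ is the product of $\sigma^2-\mu_2\sigma-\mu_1$ and a non-vanishing analytic function, and b) follows.

On the center manifold, $y=zr^0+\dot zr^1+O(z^2+\dot z^2)$, and the equation has the form stated in c). To find $A$ and $B$, let $D=d/dt$. Apply $D^j$ to $K\dot y=\tilde Ly+\tilde Q(y,y)$, multiply by $l^{(j)}$ and sum over $0\le j\le3$. By \eqref{left},
$$\chi_2D^2z+\chi_3D^3z+\sum_{j=0}^3l^{(j)}\cdot D^j\tilde Q(y,y)=l^{(3)}\cdot KD^4y\,.$$
Give $z$ weight two and $\dot z$ weight three, so that $D$ raises weights by at least one. The terms of weights four and five yield
$$\chi_2A+\alpha_0=0\,,\qquad\chi_2B+2\chi_3A+2\alpha_1=0\,,$$
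where
\begin{align*}
\alpha_0&:=l^{(0)}\cdot\tilde Q(r^0,r^0)=\sum m_i\vartheta_i\big(\nu_i^2-\tfrac13\big)\\
&=m_1^2\big(\nu_1^2-\tfrac13\big)-\tfrac23S_2+2kS_3-k^2S_4\approx0.0876\,,\\
\alpha_1&:=l^{(1)}\cdot\tilde Q(r^0,r^0)+l^{(0)}\cdot\tilde Q(r^0,r^1)=\sum m_i^3\big(2\nu_i^2+\tfrac23\nu_i-\tfrac13\big)\\
&=m_1^3\big(2\nu_1^2+\tfrac23\nu_1-\tfrac13\big)+S_3-\tfrac{10}3kS_4+2k^2S_5\approx-0.0502\,.
\end{align*}
Hence $A\approx0.62$ and $B\approx-0.43$. \qed

\subsection{Proof of Proposition \ref{pr5}}

{\bf STEP 1. Scaling.} Fix a small $\beta>0$. For $m$ near $m^*$, we reduce the first equation in \eqref{tri}, and then the second, to a parameter-dependent center manifold of class $\mathcal C^5$. This gives a triangular system for $z_1:=z(x)$, $z_2:=z(y)$ and their time derivatives. The term $\beta(Ly)_1x$ in Lemma \ref{coup} vanishes for $y\in\RR r^0$. The computation of Lemma \ref{BT} therefore gives
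\begin{align*}
\ddot z_1&=\mu_1z_1+\mu_2\dot z_1+(1-2\beta)Az_1^2+B_\beta z_1\dot z_1+\cdots,\\
\ddot z_2&=\mu_1z_2+A(z_2^2-2\beta z_1z_2)+\cdots,
\end{align*}
where $B_\beta\to B$ as $\beta\to0$. If $m-m^*$ is given weight two, the omitted terms have weight at least six in the first line and at least five in the second.

Put $b:=B_\beta/((1-2\beta)A)$, which is non-zero for small $\beta$. Given $\bar\varphi\in\RR$ and a small $\delta>0$, Lemma \ref{BT} b) provides $m=m^*+O(\delta^2)$ with $\mu_1=\delta^2$ and $\mu_2=b\bar\varphi\delta^2$. The substitution
$$z_1(t)=-\frac{\delta^2\varphi(\delta t)}{(1-2\beta)A}\,,\qquad z_2(t)=-\frac{\delta^2\zeta(\delta t)}A$$
leads to
\begin{align}
\varphi''&=\varphi-\varphi^2+\delta\,b\,(\bar\varphi-\varphi)\varphi'+O(\delta^2)\,,\label{osc}\\
\zeta''&=\zeta-\zeta^2+\frac{2\beta}{1-2\beta}\,\varphi\,\zeta+O(\delta)\,,\label{forced}
\end{align}
with errors in $\mathcal C^1$ on bounded sets. We now choose $\bar\varphi$, $\beta$ and $\delta$, in this order.

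\medskip

\noindent{\bf STEP 2. The forcing.} The equation $\varphi''=\varphi-\varphi^2$ has the homoclinic solution $\zeta_0(t)=\frac32\cosh^{-2}(t/2)$. It encloses the even periodic solutions $\varphi_r$ with $\varphi_r(0)=1+r$, $0<r<1/2$. Consider
$$I(r):=\frac{\oint\varphi_r\varphi_r'^2\,dt}{\oint\varphi_r'^2\,dt}\,,\qquad\mathcal M_r(t_0):=\int_\RR\varphi_r(t+t_0)\,\zeta_0(t)\zeta_0'(t)\,dt\,.$$
The analytic function $I$ tends to $1$ as $r\to0$ and to $6/7$ as $r\to1/2$, so its critical points are isolated. By parity $\mathcal M_r(0)=0$, and by dominated convergence
$$\frac{\mathcal M_r'(0)}r=-\frac1{2r}\int_\RR\varphi_r''\,\zeta_0^2\,dt\ \longrightarrow\ \frac12\int_\RR\zeta_0^2\cos t\,dt=\frac{6\pi}{\sinh\pi}\quad\mbox{as }\ r\to0\,.$$
We fix $r$ with $I'(r)\ne0$ and $\mathcal M_r'(0)\ne0$, and put $\bar\varphi:=I(r)$.

Now $\mathcal M_r$ is the Melnikov function of
\begin{equation}\label{mel}
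\zeta''=\zeta-\zeta^2+\frac{2\beta}{1-2\beta}\,\varphi_r(t)\,\zeta\,,
\end{equation}
and it has a simple zero. By Melnikov's theorem \cite[Theorem 4.5.3]{GH}, for small $\beta>0$ the period map of \eqref{mel} has a transverse homoclinic point to the hyperbolic fixed point $0$. We fix such a $\beta$, with $b\neq0$.

\medskip

\noindent{\bf STEP 3. Conclusion.} During one turn starting at $(1+r',0)$, the energy $\frac12\varphi'^2-\frac12\varphi^2+\frac13\varphi^3$ of a solution to \eqref{osc} changes by
$$\delta\,b\,\big(I(r)-I(r')\big)\oint\varphi_{r'}'^2\,dt+O(\delta^2)\,.$$
The leading term has a simple zero at $r'=r$. Hence \eqref{osc} has a hyperbolic periodic orbit for small $\delta>0$, which tends to $\varphi_r$ as $\delta\to0$.

Over this orbit, the period map of \eqref{forced} converges locally in $\mathcal C^1$ to that of \eqref{mel}. It thus has a transverse homoclinic point for small $\delta$. By (H2), there is a horseshoe in the three-dimensional invariant manifold lying over the periodic orbit. That orbit is hyperbolic, and the horseshoe is within $O(\delta^2)$ of the origin in the variables $(x,y)$. Applying (H3) twice, we obtain a horseshoe for the flow on the center manifold, and then for \eqref{tri}. \qed

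\section{Proofs of Theorem \ref{th} and Corollary \ref{co}}

\noindent{\sc Proof of Theorem \ref{th}, part a).} By Propositions \ref{pr4} and \ref{pr5}, there is $N_0$ such that \eqref{red} has a horseshoe for each $N\ge N_0$ and suitable $n_i$. Since $F$ is even, the change $M(t)\mapsto-M(-t)$ gives one for $\dot M=M+F(M)$ as well.

We fix $N$, and cut off $\mathcal R$ smoothly outside a ball of $X$ which contains both horseshoes in its interior. By Lemma \ref{reg} a), the truncated map is bounded and has a bounded, uniformly continuous derivative, uniformly for $q$ near $q_*$. For small $\mu$, the center manifold theorem \cite{He,VI} provides a $\mathcal C^1$ map $\Theta$ from $\ker\mathcal L$ to its orthogonal complement in $X$, with $\|\Theta\|_{\mathcal C^1}=O(\mu)$, whose graph is invariant under the truncated equation. The flow on the graph is
$$\dot v=\mu P_0\mathcal R(v+\Theta(v))\,,$$
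where $P_0$ is the projection on $\ker\mathcal L$. As $q\to q_*$ from either side, this field divided by $\mu$ converges to $\pm M+F(M)$ in $\mathcal C^1$ near the horseshoes.

By (H1), for small $\mu$ the graph contains a horseshoe $\mathcal K_0$, which lies inside the region where $\mathcal R$ has not been modified. By Lemma \ref{reg} b), its orbits are classical solutions and $\mathcal K_0$ is bounded in $\mathcal C^{1,1/2}$. By interpolation, $X$ and $\mathcal W$ induce the same topology on it. Each of its elements is within $O(\mu)$ in $L^1$ of a function $h_M\gamma$, which has zero integral and an $L^1$-norm bounded away from zero. These elements therefore change sign. By \eqref{sim}, the set $\mathcal K:=\{-\kappa\,w(\cdot/\sqrt2):w\in\mathcal K_0\}$ has the required properties. \qed

\noindent{\sc Proof of Theorem \ref{th}, part b).} Let $w_*$ be an orbit in $\mathcal K_0$. We show that its strong stable fiber has finite codimension, and so meets the dense subspace $\mathcal C_c^\infty\cap X$.

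Let $P_+$ be the finite-rank spectral projection of $\mathcal L$ for $\{4,2,0\}$, and $P_-:=I-P_+$. For $s>0$,
$$\|e^{s\mathcal L}P_-\|_{H\to X}\le C(1+s^{-3/4})e^{-2s},\qquad\|e^{-s\mathcal L}P_+\|_{H\to X}\le C\,.$$
Given $v\in P_-X$, consider the equation
$$d(s)=e^{s\mathcal L}v+\mu\int_0^se^{(s-\sigma)\mathcal L}P_-\mathcal D(\sigma)\,d\sigma-\mu\int_s^\infty e^{(s-\sigma)\mathcal L}P_+\mathcal D(\sigma)\,d\sigma\,,$$
where $\mathcal D:=\mathcal R(w_*+d)-\mathcal R(w_*)$. For small $\mu$, independently of $w_*$, the right-hand side is a contraction for the norm $\sup_{s\ge0}e^s\|d(s)\|_X$. Its fixed point satisfies
$$\|d(s)\|_X\le Ce^{-s}\|v\|_X\,,\qquad d(0)=v+\Psi(v)\,,$$
where $\Psi:P_-X\to P_+X$ vanishes at $0$ and has Lipschitz constant $O(\mu)$. If $v$ is small, $w:=w_*+d$ solves the untruncated equation \eqref{weq}.

Since $\mathcal C_c^\infty\cap X$ is dense and $P_+$ has finite rank, there is a linear map $E:P_+X\to\mathcal C_c^\infty\cap X$ with $P_+E=I$, independent of $\mu$. Take $\psi\in\mathcal C_c^\infty\cap X$ such that $d_0:=\psi-w_*(0)$ is small in $X$. By the contraction principle, the equation
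$$v_+=\Psi\big(P_-(d_0+Ev_+)\big)-P_+d_0$$
has a solution $v_+\in P_+X$ with $\|v_+\|_X\le C\|d_0\|_X$. For $v:=P_-(d_0+Ev_+)$, we obtain
$$w(0)=\psi+Ev_+\in\mathcal C_c^\infty(\RR^N)\,.$$
By Lemma \ref{reg} b) and interpolation, $w(s)-w_*(s)\to0$ in $\mathcal W$.

Through \eqref{sim}, $w$ defines a bounded classical solution of \eqref{eq} for $t\ge1$. It is smooth and compactly supported at $t=1$, and it satisfies \eqref{conv} for the element $f\in\mathcal K$ corresponding to $w_*(0)$. We translate it in time so that it starts at $t=0$. It remains to compare $U_f(\cdot,t+1)$ with $U_f(\cdot,t)$. Their profiles differ by a multiplicative factor and a dilation which tend to $1$, and by a shift along the flow which tends to $0$. These operations are uniformly continuous on the compact set $\mathcal K$, so \eqref{conv} is preserved. \qed

\noindent{\sc Proof of Corollary \ref{co}.} A suspension of the two-shift has no equilibrium, infinitely many periodic orbits, positive topological entropy, and an orbit whose $\omega$-limit set is the whole space. An orbit of period $T$ gives a solution $U_f$ which is invariant under the scaling with $\lambda=e^T$. Thus a) and b) follow from Theorem \ref{th}.

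For c), the sets of limit points in a) and b) are infinite, so it suffices to show that each $O(N)$-orbit meets $\mathcal K_0$ in a finite set. The projection on the Hermite modes of degree four is $O(N)$-equivariant and is injective on $\mathcal K_0$. We may therefore work in this finite-dimensional space, where the orbits are compact manifolds. No non-zero skew-symmetric matrix commutes with $\Gamma$. By averaging over $\Gamma$, the tangent space to an orbit at a $\Gamma$-invariant point contains no non-zero $\Gamma$-invariant vector. The $\Gamma$-invariant points of an orbit are thus isolated, and hence finite in number. \qed

\begin{thebibliography}{99}
\small

\bibitem{BKL} S. Benachour, G. Karch, Ph. Lauren\c cot, Asymptotic profiles of solutions to viscous Hamilton-Jacobi equations, J. Math. Pures Appl. 83 (2004); arXiv:0704.1207.

\bibitem{BKoL} S. Benachour, H. Koch, Ph. Lauren\c cot, Very singular solutions to a nonlinear parabolic equation with absorption. II. Uniqueness, Proc. Roy. Soc. Edinburgh Sect. A 134 (2004).

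\bibitem{BL} S. Benachour, Ph. Lauren\c cot, Very singular solutions to a nonlinear parabolic equation with absorption. I. Existence, Proc. Roy. Soc. Edinburgh Sect. A 131 (2001).

\bibitem{CV} J. A. Carrillo, J. L. V\'azquez, Asymptotic complexity in filtration equations, J. Evol. Equ. 7 (2007).

\bibitem{CDW} T. Cazenave, F. Dickstein, F. B. Weissler, Universal solutions of a nonlinear heat equation on $\RR^N$, Ann. Sc. Norm. Super. Pisa (5) 2 (2003), 77--117.

\bibitem{DP} E. N. Dancer, P. Pol\'a\v cik, Realization of vector fields and dynamics of spatially homogeneous parabolic equations, Mem. Amer. Math. Soc. 140 (1999), no. 668.

\bibitem{EK} M. Escobedo, O. Kavian, Variational problems related to self-similar solutions of the heat equation, Nonlinear Anal. 11 (1987).

\bibitem{Fe} N. Fenichel, Persistence and smoothness of invariant manifolds for flows, Indiana Univ. Math. J. 21 (1971).

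\bibitem{GL} Th. Gallay, Ph. Lauren\c cot, Asymptotic behavior for a viscous Hamilton-Jacobi equation with critical exponent, Indiana Univ. Math. J. 56 (2007); arXiv:math/0609750.

\bibitem{Gi} B. H. Gilding, The Cauchy problem for $u_t=\Delta u+|\nabla u|^q$, large-time behaviour, J. Math. Pures Appl. 84 (2005).

\bibitem{GGK} B. H. Gilding, M. Guedda, R. Kersner, The Cauchy problem for $u_t=\Delta u+|\nabla u|^q$, J. Math. Anal. Appl. 284 (2003).

\bibitem{GH} J. Guckenheimer, P. Holmes, Nonlinear Oscillations, Dynamical Systems, and Bifurcations of Vector Fields, Springer, 1983.

\bibitem{He} D. Henry, Geometric Theory of Semilinear Parabolic Equations, Lecture Notes in Math. 840, Springer, 1981.

\bibitem{HPS} M. W. Hirsch, C. C. Pugh, M. Shub, Invariant Manifolds, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{KH} A. Katok, B. Hasselblatt, Introduction to the Modern Theory of Dynamical Systems, Cambridge Univ. Press, 1995.

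\bibitem{NPQT} E. Nijholt, T. Pereira, F. C. Queiroz, D. Turaev, Chaotic behavior in diffusively coupled systems, arXiv:2308.10472.

\bibitem{Po} P. Pol\'a\v cik, Imbedding of any vector field in a scalar semilinear parabolic equation, Proc. Amer. Math. Soc. 115 (1992), 1001--1008.

\bibitem{PR} M. Prizzi, K. P. Rybakowski, Complicated dynamics of parabolic equations with simple gradient dependence, Trans. Amer. Math. Soc. 350 (1998), 3119--3130.

\bibitem{Sh} L. P. Shilnikov, On a Poincar\'e-Birkhoff problem, Math. USSR Sb. 3 (1967).

\bibitem{VI} A. Vanderbauwhede, G. Iooss, Center manifold theory in infinite dimensions, Dynamics Reported (N.S.) 1, Springer, 1992.

\bibitem{VZ} J. L. V\'azquez, E. Zuazua, Complexity of large time behaviour of evolution equations with bounded data, Chinese Ann. Math. Ser. B 23 (2002).

\bibitem{Wa} C. E. Wayne, Invariant manifolds for parabolic partial differential equations on unbounded domains, Arch. Rational Mech. Anal. 138 (1997).

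\bibitem{Ya} K. Yagasaki, Periodic perturbations of codimension-two bifurcations with a double zero eigenvalue in dynamical systems with symmetry, arXiv:2302.06861.

\end{thebibliography}

\end{document}
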